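\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\oz}{\overline{z}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\re}{Re}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Quest}{Question}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\title[Cartan-Hadamard in rank two]{The Cartan-Hadamard theorem near a symmetric space of rank two}
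\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete Riemannian manifold whose curvature tensor is close to that of an irreducible, non-compact symmetric space of rank two is aspherical. Nothing is assumed about the diameter or the injectivity radius. The same holds for all non-flat, non-positively curved symmetric spaces of rank two if the curvature is also almost parallel. The manifolds in question need not admit any metric of non-positive curvature, and the statement is false for a product of three hyperbolic planes.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
The Cartan-Hadamard theorem is the prototype of a local-to-global result in Riemannian geometry. It implies that a complete manifold with sectional curvature $K\leq 0$ is aspherical, meaning that its universal cover is contractible. One would like to know how much positive curvature this conclusion tolerates. Some normalization is needed, since a large round sphere has very little curvature. Bounding the diameter is not enough either: Gromov \cite{Gro78} found metrics on $\Sph^3$ with diameter $1$ and $K\leq\epsilon$ for every $\epsilon>0$, see also \cite{BG88}, \cite{Bav87}. With a lower curvature bound in addition, one has the following result, conjectured by Gromov and proved by Fukaya and Yamaguchi.

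\begin{Thm}[{\cite[Theorem 0.1]{FY91}}]
\label{Thm:FY}
There is an $\epsilon=\epsilon(n,D)>0$ such that a closed $n$-manifold with diameter at most $D$ and $-1\leq K<\epsilon$ is covered by $\R^n$.
\end{Thm}

This paper is about statements which, like the Cartan-Hadamard theorem itself, have purely local hypotheses. We drop the diameter bound, and ask instead that the curvature resembles that of a fixed model. Throughout, $X$ is a simply connected symmetric space with $K\leq 0$, base point $o$ and curvature tensor $R^X$.

\begin{Def}
A Riemannian manifold $(M,g)$ with curvature tensor $R$ is \textbf{$\epsilon$-pinched around $X$} if for each $p\in M$ there is a linear isometry $I$ from $T_oX$ onto $T_pM$ with
\[\vert I^*R_p-R^X_o\vert\leq \epsilon.\]
It is \textbf{strongly $\epsilon$-pinched} around $X$ if also $\vert \nabla R\vert\leq\epsilon$ everywhere.
\end{Def}

\begin{Quest}
\label{Quest:Main}
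For which $X$ is there an $\epsilon=\epsilon(X)>0$ such that all complete manifolds which are (strongly) $\epsilon$-pinched around $X$ are aspherical?
\end{Quest}

If $X$ has a factor $\R^d$ with $d\geq 2$, there is no such $\epsilon$, as one can replace the factor by a large sphere. If $X$ is negatively curved there is one, because $K<0$ is an open condition. The first remaining case is rank two, where $X$ is full of flat planes but has no flat factor $\R^2$. We settle this case.

\begin{Thm}
\label{Thm:Main}
Let $X$ be non-flat and of rank two. Then there is an $\epsilon=\epsilon(X)>0$ such that every complete manifold which is strongly $\epsilon$-pinched around $X$ is aspherical. If $X$ is Einstein, in particular if $X$ is irreducible, it suffices that the manifold is $\epsilon$-pinched around $X$.
\end{Thm}

This covers $SL(3,\R)/SO(3)$, the spaces $SO_0(2,n)/(SO(2)\times SO(n))$ and $\Hyp^2\times\Hyp^2$, among others. The theorem cannot be proved by deforming the metric to one with $K\leq 0$.

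\begin{Thm}
\label{Thm:IntroNoNPC}
For every $\epsilon>0$ there is a closed $4$-manifold which is strongly $\epsilon$-pinched around $\Hyp^2\times\Hyp^2$ and has no metric of non-positive sectional curvature.
\end{Thm}

Nor can the assumption on the rank be left out.

\begin{Thm}
\label{Thm:IntroRank3}
For every $\epsilon>0$ there is a complete metric on $\Sph^3\times\R^3$ which is strongly $\epsilon$-pinched around $\Hyp^2\times\Hyp^2\times\Hyp^2$.
\end{Thm}

\noindent Theorem \ref{Thm:Rank3} is a more general version. Together with Theorem \ref{Thm:Main}, it answers Question \ref{Quest:Main} for strong pinching in all dimensions up to five (Corollary \ref{Cor:LowDim}).

The closest earlier results we know of are Theorem \ref{Thm:FY} and the work of Min-Oo and Ruh \cite{MR81} on almost symmetric spaces of non-compact type. Their conclusions are stronger than ours, but they concern closed manifolds, with $\epsilon$ depending on the diameter. Gromov and Thurston \cite{GT87} showed that a manifold pinched around $\Hyp^n$ need not be hyperbolic once the diameter bound is dropped. In higher rank there is also the local-to-global principle of Kapovich, Leeb and Porti \cite{KLP14}, which is about regular quasi-geodesics in $X$ itself. For no $X$ of rank two have we found an earlier result which even prevents a closed, arbitrarily well pinched manifold from being simply connected.

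Our starting point is a roundabout proof that $X$ has no minimal spheres. Evaluating an invariant polynomial on the derivative of a harmonic map gives a holomorphic differential, as in the work of Hopf and of Hitchin \cite{Hit87}, and on a sphere this differential is zero. In rank two, a single polynomial is non-zero on all flat planes. The tangent planes of the sphere are therefore negatively curved, which the Gauss-Bonnet theorem forbids. We show that this proof survives a perturbation of the curvature. Asphericity then follows by the principle of Sacks and Uhlenbeck \cite{SU81}. There are three difficulties.
\begin{itemize}
\item The differential is only almost holomorphic, so it may have zeros of negative index. The error per unit area is small, but there is no bound on the area.
\item A minimal surface has no lower bound on its curvature or injectivity radius. Any correction of the differential has to be estimated without these.
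\item The manifold may be non-compact and collapsed. We therefore work with minimal planes of finite area instead of minimal spheres.
\end{itemize}

Section \ref{Section:Tensors} states a general criterion for asphericity, along with the result about surfaces on which it rests. The criterion is proved in Section \ref{Section:NoGo} and applied to symmetric spaces in Section \ref{Section:Symm}. The examples are in Section \ref{Section:Examples}. Section \ref{Section:Surface} contains the proof of the result about surfaces, which is the heart of the matter. Two arguments of a more standard nature, on the harmonic map flow and on smoothing, are given in Appendices \ref{App:Flow} and \ref{App:Smooth}.

Manifolds are connected and metrics are smooth. The sectional curvature of a plane with orthonormal basis $e_1,e_2$ is $\ip{R(e_1,e_2)e_2}{e_1}$. On $\C$ we use $z=x+iy$, $\partial=\partial/\partial z$, $\db=\partial/\partial\oz$ and $\Delta_0=4\partial\db$, and $D_r$ is the open disc of radius $r$ around $0$. The metric $e^{2\sigma}\vert dz\vert^2$ has curvature $-e^{-2\sigma}\Delta_0\sigma$.

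\section{Almost Parallel Tensors}
\label{Section:Tensors}
Let $Q$ be a smooth, real, symmetric, covariant $k$-tensor on $(M,g)$, extended complex linearly in each argument. For a plane $P\subset T_pM$ with orthonormal basis $e_1,e_2$, put $Z\coloneqq\frac12(e_1-ie_2)$ and
\[\vert Q(P)\vert\coloneqq \vert Q(Z,\dots,Z)\vert,\qquad \vert DQ(P)\vert\coloneqq\vert(\nabla_{\overline Z}Q)(Z,\dots,Z)\vert.\]
Another basis changes $Z$ by a phase and possibly a conjugation, so both numbers depend only on $P$. The following criterion permits positive curvature on the planes where $Q$ is large.

\begin{Thm}
\label{Thm:Criterion}
Let $(M,g)$ be complete with bounded curvature, and let $Q$ be a bounded symmetric $k$-tensor, $k\geq2$. Assume that every tangent plane $P$ satisfies
\begin{equation}
K(P)\leq \frac12,\qquad \vert DQ(P)\vert\leq\frac1{20},\qquad \vert Q(P)\vert\leq 2\implies K(P)\leq-2.
\label{eq:Criterion}
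\end{equation}
Then $M$ is aspherical.
\end{Thm}

The constants depend neither on $k$ nor on the dimension. Behind the criterion is a statement about surfaces, which we prove in Section \ref{Section:Surface}.

\begin{Thm}
\label{Thm:Surface}
Let $k\geq2$. There is no pair consisting of a smooth metric $h=e^{2\sigma}\vert dz\vert^2$ of finite area on $\C$ and a smooth function $F\colon\C\to\C$ such that $e^{-k\sigma}F$ is bounded and
\begin{equation}
K_h\leq1,\qquad \vert\db F\vert\leq\frac1{10}e^{(k+1)\sigma},\qquad \vert F\vert\leq e^{k\sigma}\implies K_h\leq-1
\label{eq:Surface}
\end{equation}
hold at every point.
\end{Thm}

\begin{Rem}
The metric $h$ is not assumed to be complete, so the theorem applies to a punctured sphere. One should think of $F\,dz^k$ as an almost holomorphic differential whose zeros are surrounded by negative curvature.
\end{Rem}

\section{Minimal Planes - A No-Go Theorem}
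\label{Section:NoGo}
We will rule out harmonic planes for $g$ and for slowly varying conformal changes of $g$. The conformal factor is what lets us handle non-compact manifolds.

\begin{Thm}
\label{Thm:NoGo}
Let $(M,g)$ and $Q$ be as in Theorem \ref{Thm:Criterion}. Fix $0<\delta\leq\frac12$ with $k\delta\sup\vert Q\vert\leq\frac1{20}$, and let $\psi\geq0$ be a smooth function with $\vert\nabla\psi\vert\leq\delta$. Then every harmonic map $u\colon\C\to(M,e^{2\psi}g)$ of finite energy is constant.
\end{Thm}

\begin{proof}
Suppose $u$ is not constant. We first obtain \eqref{eq:Surface}, with room to spare, for the induced metric, and then remove the branch points.

The Hopf differential $e^{2\psi}g(u_z,u_z)$ is entire and integrable, hence zero. So $u^*g=\lambda\vert dz\vert^2$ for a smooth function $\lambda\geq0$, which is integrable since $\psi\geq0$. The zeros of $\lambda$ are isolated, because $u_z$ is a non-trivial holomorphic section of $u^*TM\otimes\C$.

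The Levi-Civita connection of $e^{2\psi}g$ is $\nabla_UV+d\psi(U)V+d\psi(V)U-g(U,V)\nabla\psi$. Where $\lambda>0$, the harmonic map equation therefore reads
\begin{equation}
\nabla_{\oz}u_z=\frac\lambda2(\nabla\psi)^\perp.
\label{eq:Harmonic}
\end{equation}
Thus the second fundamental form $II$ with respect to $g$ has trace $2(\nabla\psi)^\perp$. Let $P$ be the tangent plane of $u$ and $K_\lambda$ the curvature of $\lambda\vert dz\vert^2$. The Gauss equation gives
\[K_\lambda\leq K(P)+\tfrac14\vert\Tr II\vert^2\leq K(P)+\tfrac14.\]
Put $F\coloneqq Q(u_z,\dots,u_z)$. Since $u_z=\sqrt\lambda\,Z$, we have $\vert F\vert=\lambda^{k/2}\vert Q(P)\vert$, so $\lambda^{-k/2}F$ is bounded. Moreover,
\[\db F=(\nabla_{u_{\oz}}Q)(u_z,\dots,u_z)+kQ(\nabla_{\oz}u_z,u_z,\dots,u_z).\]
From \eqref{eq:Criterion}, \eqref{eq:Harmonic} and the choice of $\delta$ we get, wherever $\lambda>0$,
\begin{equation}
K_\lambda\leq\frac34,\qquad\vert\db F\vert\leq\frac1{10}\lambda^{(k+1)/2},\qquad\vert F\vert\leq2\lambda^{k/2}\implies K_\lambda\leq-\frac74.
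\label{eq:Slack}
\end{equation}

Choose a locally finite family of disjoint closed discs $U_j$, one centred at each zero $z_j$ of $\lambda$. Let $\beta_j\geq0$ be a cutoff function supported in the interior of $U_j$ and equal to $1$ on a smaller concentric open disc $U_j'$. Define
\[e^{2\sigma}\coloneqq\lambda+\sum_jt_j\beta_je^{\vert z\vert^2},\]
with numbers $t_j>0$ so small that $h=e^{2\sigma}\vert dz\vert^2$ has finite area. As $e^{2\sigma}\geq\lambda$, the function $e^{-k\sigma}F$ is bounded and the middle condition of \eqref{eq:Surface} holds. We claim that the other two conditions hold on $U_j$ once $t_j$ is small enough.

On the compact set $U_j\setminus U_j'$, the function $\lambda$ is positive and $e^{2\sigma}\to\lambda$ in $C^2$ as $t_j\to0$, so there the claim follows from \eqref{eq:Slack}. On $U_j'\setminus\{z_j\}$, write $\mu\coloneqq t_je^{\vert z\vert^2}$ and $w\coloneqq\lambda/(\lambda+\mu)$. The convexity of $(a,b)\mapsto\log(e^a+e^b)$ gives
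\[\Delta_0\log(\lambda+\mu)\geq w\Delta_0\log\lambda+(1-w)\Delta_0\log\mu,\]
which is the same as
\begin{equation}
K_h\leq w^2K_\lambda-\frac{2(1-w)^2}{\mu}.
\label{eq:Sum}
\end{equation}
In particular $K_h\leq\frac34$. Fix $0<w_0<1$ with $w_0^{k/2}\geq\frac12$ and $w_0^2\geq\frac47$. Where $w\leq w_0$, \eqref{eq:Sum} gives $K_h\leq-1$ if $t_j$ is small. Where $w\geq w_0$ and $\vert F\vert\leq e^{k\sigma}$, we have $\vert F\vert\leq2\lambda^{k/2}$, so $K_h\leq-\frac74w_0^2\leq-1$. Since $w\leq w_0$ near $z_j$, we also have $K_h(z_j)\leq -1$ by continuity. This proves the claim, and the pair $(h,F)$ contradicts Theorem \ref{Thm:Surface}.
\end{proof}

The passage to topology is provided by the next result. For closed manifolds it is due to Sacks and Uhlenbeck \cite{SU81}. Appendix \ref{App:Flow} has a proof in the generality we need.

\begin{Prop}
\label{Prop:SU}
Let $N$ be a complete Riemannian manifold such that, for each $\epsilon>0$, one has $K\leq\epsilon$ outside a compact set. If all harmonic maps $\C\to N$ of finite energy are constant, then $N$ is aspherical.
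\end{Prop}

\begin{proof}[Proof of Theorem \ref{Thm:Criterion}]
If $M$ is closed, take $\psi=0$. A complete, non-compact manifold of bounded curvature has a smooth, proper, non-negative function with bounded gradient and bounded Hessian \cite{Tam10}. In that case, let $\psi$ be a positive multiple of such a function, scaled so that $\vert\nabla\psi\vert\leq\delta$. The metric $e^{2\psi}g\geq g$ is complete. Its sectional curvature is bounded by $Ce^{-2\psi}$, which tends to zero at infinity. In both cases, Theorem \ref{Thm:NoGo} lets us apply Proposition \ref{Prop:SU} to $(M,e^{2\psi}g)$.
\end{proof}

\section{Curvature of Symmetric Spaces of Rank Two}
\label{Section:Symm}
The tensor we use is built from the curvature. On any Riemannian manifold, let $J_v\coloneqq R(\cdot,v)v$ be the Jacobi operator, and let $Q$ be the symmetric $24$-tensor with
\begin{equation}
Q(v,\dots,v)\coloneqq\Tr\left(J_v^{12}\right).
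\label{eq:QDef}
\end{equation}
The reason for the exponent is that the angles in a root system are multiples of $\pi/12$.

\begin{Lem}
\label{Lem:Roots}
Let $X$ be non-flat and of rank two, and let $P\subset T_oX$ be a plane with $K(P)=0$. Then $\vert Q(P)\vert>0$.
\end{Lem}

\begin{proof}
We use the structure theory in \cite[Chapters V-VII, X]{Hel78}. A plane of zero curvature is an abelian subspace of $T_oX$, and it is a maximal one as the rank is two. The operators $J_v$, $v\in P$, are simultaneously diagonalizable. Apart from $0$, their eigenvalues are $-\alpha(v)^2$, with multiplicities $m_\alpha\geq 1$, where $\alpha\in P^*$ runs over the positive restricted roots. Hence
\[Q(v,\dots,v)=\sum_\alpha m_\alpha\alpha(v)^{24}\]
for $v\in P$, and then also for $v\in P\otimes\C$. The sum is not empty since $X$ is not flat.

Write $\alpha(e_1)+i\alpha(e_2)=\vert\alpha\vert e^{i\theta_\alpha}$, so that $\alpha(Z)=\frac12\vert\alpha\vert e^{-i\theta_\alpha}$. If $X$ is irreducible, the roots form a system of type $A_2$, $B_2$, $BC_2$ or $G_2$, and the angle between two roots is a multiple of $\pi/4$ or of $\pi/6$. If $X$ is reducible, two roots are proportional or orthogonal. In all cases $24(\theta_\alpha-\theta_\beta)\in2\pi\Z$. The numbers $\alpha(Z)^{24}$ thus have the same argument, and
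\[\vert Q(P)\vert=2^{-24}\sum_\alpha m_\alpha\vert\alpha\vert^{24}>0.\qedhere\]
\end{proof}

For Einstein models, the bound on $\nabla R$ can be arranged by changing the metric. This is shown in Appendix \ref{App:Smooth}.

\begin{Prop}
\label{Prop:Smooth}
Let $X$ be Einstein and non-flat. For each $\delta>0$ there is an $\epsilon>0$ such that every complete manifold which is $\epsilon$-pinched around $X$ also has a complete metric which is strongly $\delta$-pinched around $X$.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
By Proposition \ref{Prop:Smooth}, we may assume that $(M,g)$ is strongly $\epsilon$-pinched around $X$, with $\epsilon\leq 1$. By Lemma \ref{Lem:Roots} and the compactness of the Grassmannian, there is an $a>0$ such that
\[\max\{\vert Q(P)\vert,-K(P)\}\geq2a\]
for all planes $P\subset T_oX$. The tensor \eqref{eq:QDef} is a universal polynomial in the curvature. So $Q$ is bounded on $M$, and for small $\epsilon$ all planes tangent to $M$ satisfy
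\[K(P)\leq C\epsilon,\qquad\vert DQ(P)\vert\leq C\epsilon,\qquad\vert Q(P)\vert\leq a\implies K(P)\leq-a,\]
where $C$ depends only on $X$. Now replace the metric $g$ by $\frac a2g$ and the tensor $Q$ by $(\frac a2)^{11}Q$. This multiplies $K(P)$ and $\vert Q(P)\vert$ by $\frac2a$, and $\vert DQ(P)\vert$ by $(\frac2a)^{3/2}$. Hence \eqref{eq:Criterion} holds when $\epsilon$ is small in terms of $X$, and Theorem \ref{Thm:Criterion} applies.
\end{proof}

\begin{Rem}
Pinching gives more than $K\leq\epsilon$ and negative Ricci curvature, and more is needed. For $r_0\geq1$, let $W(r)\coloneqq1+r^2-(r_0+r_0^3)/r$. With a suitable period for $t$, the AdS-Schwarzschild metric
\[W^{-1}dr^2+Wdt^2+r^2g_{\Sph^2},\qquad r\geq r_0,\]
is a complete metric on $\R^2\times\Sph^2$ with $\Ric=-3g$. Its curvature operator has the eigenvalues $-1+\nu$ and $-1-\nu/2$, where $\nu=(r_0+r_0^3)/r^3$. So $-2\leq K\leq r_0^{-2}$, although the manifold is not aspherical.
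\end{Rem}

\section{Two Families of Examples}
\label{Section:Examples}
\subsection{Slowly twisted surface bundles}
The obstruction used below, which comes from a single Dehn twist, is due to Kapovich and Leeb \cite{KL96}.

\begin{proof}[Proof of Theorem \ref{Thm:IntroNoNPC}]
Let $\Sigma$ be a closed oriented surface of genus two, and let $\tau$ be the Dehn twist along a curve which separates $\Sigma$ into two one-holed tori. The space of hyperbolic metrics on $\Sigma$ is connected, so there is a smooth family $h_s$, $s\in\R$, of such metrics with $h_{s+1}=\tau^*h_s$. It defines a metric on the fibres of the mapping torus $Y\to\R/\Z$ of $\tau$.

Let $(B,g_B)$ be a closed hyperbolic surface, with a smooth map $f\colon B\to\R/\Z$ which is onto on $\pi_1$. On the corresponding cyclic cover $B_N$ of degree $N$, we can write $f=Nf_N$, where $f_N\colon B_N\to\R/\Z$ is again onto on $\pi_1$. Give $M_N\coloneqq f_N^*Y$ the metric $g_B+h_{f_N}$. The curvature and its covariant derivative depend smoothly on the $3$-jet of $f_N$, and they are those of $\Hyp^2\times\Hyp^2$ when the derivatives of $f_N$ vanish. These derivatives are $\mathcal O(1/N)$ and $Y$ is compact. So $M_N$ is strongly $\mathcal O(1/N)$-pinched around $\Hyp^2\times\Hyp^2$.

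The group $\pi_1(M_N)$ contains $\pi_1(\Sigma)=G_1*_{\langle b\rangle}G_2$, where the class $b$ of the separating curve is a commutator in both $G_1$ and $G_2$. A loop in $B_N$ on which $f_N$ has degree one has a lift $t\in\pi_1(M_N)$ acting on $\pi_1(\Sigma)$ as a Dehn twist. After possibly inverting $b$, this means that $t$ centralizes $G_1$ and $bt$ centralizes $G_2$.

Suppose $M_N$ has a metric with $K\leq0$. By the flat torus theorem \cite[II.7.1]{BH99}, the group $\langle b,t\rangle\cong\Z^2$ acts by translations on a flat plane in the universal cover. Let $v_\gamma$ be the translation vector of $\gamma$. For $\gamma\neq1$, the centralizer of $\gamma$ acts by translations on the $\R$-factor of the union of the axes of $\gamma$ \cite[II.6.8]{BH99}. This is a homomorphism to $\R$ which sends $b$ to $\ip{v_b}{v_\gamma}/\vert v_\gamma\vert$. Since $b$ is a commutator in the centralizers of $t$ and of $bt$, we get
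\[\ip{v_b}{v_t}=0=\ip{v_b}{v_b+v_t}.\]
So $v_b=0$, which is impossible as $b$ acts freely.
\end{proof}

\subsection{Closing up a flat of dimension three}
A \textbf{total foliation} of a $3$-manifold is a triple of smooth codimension one foliations whose tangent planes meet only in zero at every point. Hardorp \cite{Har80} proved that every closed orientable $3$-manifold has one, see also \cite{ADN12}. On $\Sph^3$, this gives a coframe $\theta_1,\theta_2,\theta_3$ with $\theta_i\wedge d\theta_i=0$, that is,
\begin{equation}
d\theta_i=\sum_{j\neq i}a_{ij}\,\theta_i\wedge\theta_j
\label{eq:Total}
\end{equation}
for smooth functions $a_{ij}$. We let this coframe play the role of the coordinate differentials of a flat. Theorem \ref{Thm:IntroRank3} is a special case of the outcome.

\begin{Thm}
\label{Thm:Rank3}
Let $X=X_1\times X_2\times X_3\times X'$ have dimension $n$, where each $X_i$ is a line or a hyperbolic plane of any curvature, and $X'$ may be a point. For every $\epsilon>0$, the manifold $\Sph^3\times\R^{n-3}$ has a complete metric which is strongly $\epsilon$-pinched around $X$.
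\end{Thm}

\begin{proof}
By taking products, we may assume that $X'$ is a point. Suppose first that each $X_i$ is a plane, with metric $dy_i^2+\cosh^2(c_iy_i)\,dx_i^2$. For $L\geq1$, put
\[\omega_i\coloneqq L\cosh(c_iy_i)\,\theta_i,\qquad g_L\coloneqq\sum_{i=1}^3\left(dy_i^2+\omega_i^2\right)\]
on $\Sph^3\times\R^3$. This metric is complete, since the projection to $\R^3$ is proper and does not increase distances. By \eqref{eq:Total},
\[d\omega_i=c_i\tanh(c_iy_i)\,dy_i\wedge\omega_i+\sum_{j\neq i}b_{ij}\,\omega_i\wedge\omega_j,\qquad b_{ij}\coloneqq\frac{a_{ij}}{L\cosh(c_jy_j)}.\]
Without the $b_{ij}$, these are the structure equations of $X$. The dual orthonormal frame consists of $\partial_{y_i}$ and $(L\cosh(c_iy_i))^{-1}E_i$, where the $E_i$ are dual to the $\theta_i$. The functions $b_{ij}$ and their derivatives of any fixed order along this frame are uniformly $\mathcal O(1/L)$. The functions $\tanh(c_iy_i)$ have the same bounded derivatives as on $X$. The components of $R$ and $\nabla R$ in an orthonormal frame are universal polynomials in the structure functions and their derivatives along the frame. Hence $g_L$ is strongly $\mathcal O(1/L)$-pinched around $X$.

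If $X_i$ is a line, omit the coordinate $y_i$ and put $c_i=0$. The computation is the same.
\end{proof}

\begin{Cor}
\label{Cor:LowDim}
Let $2\leq\dim X\leq5$. There is an $\epsilon>0$ such that all complete manifolds strongly $\epsilon$-pinched around $X$ are aspherical if and only if $X$ is non-flat and of rank at most two.
\end{Cor}

\begin{proof}
One direction is Theorem \ref{Thm:Main} and, in rank one, the Cartan-Hadamard theorem. Any other $X$ of these dimensions either has a factor $\R^2$, which can be replaced by a large sphere, or is the product of a line and two hyperbolic planes. The latter is covered by Theorem \ref{Thm:Rank3}.
\end{proof}

\section{Proof of the Surface Theorem}
\label{Section:Surface}
Assume that $(h,F)$ is a pair as in Theorem \ref{Thm:Surface}. Write $K$, $dA$ and $\Delta=e^{-2\sigma}\Delta_0$ for the curvature, the area form and the Laplacian of $h$, and put
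\[q\coloneqq e^{-k\sigma}F,\qquad m\coloneqq k-1\geq1.\]
We do not try to make $F$ holomorphic. We only correct it so that its $\db$-derivative is bounded by the function itself. This extra freedom gives a positive zeroth order term where $q$ is large, and the curvature gives one where $q$ is small. The same division of labour is familiar from the linearized vortex equations \cite{JT80}. The corrected function turns out to be zero, which makes $q$ small and $K$ negative on most of the surface.

\subsection{A Bochner formula}
For an integer $l$, define
\[A_lf\coloneqq e^{(l-1)\sigma}\partial\left(e^{-l\sigma}f\right),\qquad B_lf\coloneqq e^{-(l+1)\sigma}\db\left(e^{l\sigma}f\right).\]
These are the raising and lowering operators of Guillemin and Kazhdan \cite{GK80}. We abbreviate $A\coloneqq A_m$ and $B\coloneqq B_{m+1}=B_k$. The assumption \eqref{eq:Surface} becomes
\begin{equation}
K\leq1,\qquad\vert Bq\vert\leq\frac1{10},\qquad\vert q\vert\leq1\implies K\leq-1.
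\label{eq:q}
\end{equation}
Integration by parts shows that $-B$ is the formal adjoint of $A$ with respect to $dA$. With $\nabla'\coloneqq\partial-m\sigma_z$ and $\nabla''\coloneqq\db+m\sigma_{\oz}$, we have
\[A=e^{-\sigma}\nabla',\qquad BA=e^{-2\sigma}\nabla''\nabla',\qquad\nabla'\nabla''-\nabla''\nabla'=2m\sigma_{z\oz}=-\frac m2Ke^{2\sigma}.\]
We insert this into
\[\partial\db\vert\eta\vert^2=\vert\nabla'\eta\vert^2+\vert\nabla''\eta\vert^2+\re\left(\overline\eta\,(\nabla''\nabla'\eta+\nabla'\nabla''\eta)\right)\]
and drop the term $\vert\nabla''\eta\vert^2$. The result is
\begin{equation}
\frac14\Delta\vert\eta\vert^2\geq\vert A\eta\vert^2+2\re\left(\overline\eta\,BA\eta\right)-\frac m2K\vert\eta\vert^2,
\label{eq:Bochner}
\end{equation}
valid almost everywhere for complex-valued $\eta\in W^{2,4}_{loc}$.

\subsection{The $C^0$-estimate}
Let $V\colon\C\to[0,m]$ be the Lipschitz function
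\[V(w)\coloneqq m\min\{1,2\vert w\vert\}.\]
For $t\in[0,1]$ and $r>0$, we consider the Dirichlet problem
\begin{equation}
BA\eta=V(q+A\eta)\,\eta-tBq\quad\text{in }D_r,\qquad\eta=0\quad\text{on }\partial D_r.
\label{eq:Dirichlet}
\end{equation}
Put $\eta_0\coloneqq\frac1{2\sqrt m}$ and $\eta_1\coloneqq\frac2{5m}$, and note that $\eta_1<\eta_0$.

\begin{Lem}
\label{Lem:C0}
If $\eta\in W^{2,4}(D_r)$ solves \eqref{eq:Dirichlet} and $\norm{\eta}_\infty\leq\eta_0$, then $\norm{\eta}_\infty\leq\eta_1$.
\end{Lem}

\begin{proof}
By \eqref{eq:q}, \eqref{eq:Bochner} and \eqref{eq:Dirichlet},
\[\frac14\Delta\vert\eta\vert^2\geq \mathcal{P}-\frac15\vert\eta\vert,\qquad \mathcal{P}\coloneqq\vert A\eta\vert^2+\left(2V(q+A\eta)-\frac m2K\right)\vert\eta\vert^2.\]
We claim that $\mathcal{P}\geq\frac m2\vert\eta\vert^2$. Every point falls under one of three cases.
\begin{itemize}
\item If $\vert q\vert\leq1$, then $K\leq-1$, and the claim follows as $V\geq0$.
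\item If $\vert q+A\eta\vert\geq\frac12$, then $V(q+A\eta)=m$, and the claim follows as $K\leq1$.
\item If $\vert q\vert>1$ and $\vert q+A\eta\vert<\frac12$, then $\vert A\eta\vert^2>\frac14\geq m\vert\eta\vert^2$, and the claim again follows from $K\leq1$.
\end{itemize}
Consequently $\Delta\vert\eta\vert^2\geq2m\vert\eta\vert(\vert\eta\vert-\eta_1)$. So $\vert\eta\vert^2$ is subharmonic on the open set $\{\vert\eta\vert>\eta_1\}$ and equals $\eta_1^2$ on its boundary. By the maximum principle, this set is empty.
\end{proof}

\subsection{Correcting the differential}
\begin{Prop}
\label{Prop:Correct}
There is an $\eta\in W^{2,4}_{loc}(\C)$ such that $\tilde q\coloneqq q+A\eta$ satisfies
\begin{equation}
\vert B\tilde q\vert\leq\vert\tilde q\vert\qquad\text{and}\qquad\int_\C\vert\tilde q-q\vert^2\,dA\leq\frac1{25}\Area(h).
\label{eq:Correct}
\end{equation}
\end{Prop}

\begin{proof}
\noindent\textbf{Step 1 -- The linear problem:}
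Fix $r$, and let $W\colon D_r\to[0,m]$ be continuous. For $f$ vanishing on $\partial D_r$, one has $4\int\vert\partial f\vert^2\,dx\,dy=\int\vert\nabla f\vert^2\,dx\,dy$. Applied to $f=e^{-m\sigma}\eta$, this shows that the Hermitian form $\int(\vert A\eta\vert^2+W\vert\eta\vert^2)\,dA$ is coercive on $W^{1,2}_0(D_r)$, uniformly in $W$. Hence
\[BA\eta-W\eta=-Bq,\qquad\eta_{\vert\partial D_r}=0,\]
has a unique solution. The operator $BA$ has smooth coefficients and principal part $\frac14e^{-2\sigma}\Delta_0$. By the $L^p$-estimates, the solution is bounded in $W^{2,4}(D_r)$ independently of $W$, and it depends continuously on $W\in L^\infty$.

\noindent\textbf{Step 2 -- The non-linear problem:}
For $\xi\in C^1(\overline{D_r})$, let $T(\xi)$ be the solution from Step 1 with $W=V(q+A\xi)$. Since $W^{2,4}(D_r)$ embeds compactly in $C^1(\overline{D_r})$, the map
\[\xi\mapsto\frac{T(\xi)}{\max\{1,\norm{T(\xi)}_\infty/\eta_0\}}\]
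is a continuous self-map of $C^1(\overline{D_r})$ with precompact image. By Schauder's theorem it has a fixed point $\eta=tT(\eta)$. Here $0<t\leq1$ and $\norm{\eta}_\infty\leq\eta_0$, with equality if $t<1$. This $\eta$ solves \eqref{eq:Dirichlet}, so Lemma \ref{Lem:C0} gives $\norm{\eta}_\infty\leq\eta_1<\eta_0$. Therefore $t=1$. Multiplying \eqref{eq:Dirichlet} by $\overline\eta$ and integrating gives
\begin{equation}
\int_{D_r}\vert A\eta\vert^2\,dA\leq\int_{D_r}\vert Bq\vert\,\vert\eta\vert\,dA\leq\frac{\eta_1}{10}\Area(h)\leq\frac1{25}\Area(h).
\label{eq:L2}
\end{equation}

\noindent\textbf{Step 3 -- Exhausting the plane:}
The solutions from Step 2 satisfy $\vert\eta\vert\leq\eta_1$ and $\vert BA\eta\vert\leq\frac12$ for all $r$. By the interior $L^p$-estimates, they converge along some sequence $r\to\infty$, weakly in $W^{2,4}_{loc}$ and strongly in $C^1_{loc}$. The limit $\eta$ inherits the bound \eqref{eq:L2} and solves $B\tilde q=V(\tilde q)\eta$. Finally, $\vert V(\tilde q)\eta\vert\leq2m\eta_1\vert\tilde q\vert\leq\vert\tilde q\vert$.
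\end{proof}

\subsection{A Liouville theorem}
The next lemma is a variant of the Liouville theorem for pseudo-analytic functions, compare \cite{BU97}.

\begin{Lem}
\label{Lem:Liouville}
Let $a\in L^2(\C)$ be continuous and non-negative, and let $G\in W^{1,4}_{loc}(\C)$ satisfy $\vert\db G\vert\leq a\vert G\vert$. If $\vert G\vert^s$ is integrable for some $s>0$, then $G=0$.
\end{Lem}

\begin{proof}
Write $\db G=\alpha G$ with $\vert\alpha\vert\leq a$. On any disc, the Cauchy transform gives a function $w\in W^{1,4}$ with $\db w=\alpha$, and then $e^{-w}G$ is holomorphic. Suppose $G$ is not identically zero. It follows that $\log\vert G\vert\in W^{1,1}_{loc}$, and that
\[\Delta_0\log\vert G\vert\geq4\re\partial\alpha\]
in the sense of distributions. Let $\ell(r)$ be the mean of $\log\vert G\vert$ over $\partial D_r$, which is finite. For $r>1$, we test the inequality against the Lipschitz function which equals $\log r$ on $D_1$, equals $\log(r/\vert z\vert)$ on $D_r\setminus D_1$, and vanishes elsewhere. This gives
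\[2\pi\left(\ell(r)-\ell(1)\right)\geq-2\int_{D_r\setminus D_1}\frac a{\vert z\vert}\,dx\,dy\geq-2\norm{a}_{L^2}\sqrt{2\pi\log r}.\]
By Jensen's inequality, the mean of $\vert G\vert^s$ over $\partial D_r$ is at least $e^{s\ell(r)}$, which exceeds $1/r$ for large $r$. Then $\vert G\vert^s$ is not integrable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Surface}]
Let $\tilde q$ be as in Proposition \ref{Prop:Correct}, and put $G\coloneqq e^{k\sigma}\tilde q$. Then $\vert\db G\vert\leq e^\sigma\vert G\vert$, and $e^\sigma\in L^2(\C)$ because the area is finite. Since $q$ is bounded, \eqref{eq:Correct} also gives
\[\int_\C\vert G\vert^{2/k}\,dx\,dy=\int_\C\vert\tilde q\vert^{2/k}\,dA\leq\int_\C\left(1+\vert\tilde q\vert^2\right)dA<\infty.\]
So $\tilde q=0$ by Lemma \ref{Lem:Liouville}. Now \eqref{eq:Correct} shows that the set $S\coloneqq\{\vert q\vert>1\}$ has at most $\frac1{25}$ of the total area. By \eqref{eq:q},
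\[\int_{D_r}\Delta_0\sigma\,dx\,dy=-\int_{D_r}K\,dA\geq\Area_h(D_r\setminus S)-\Area_h(S),\]
and the right hand side is positive for large $r$. The mean of $\sigma$ over $\partial D_r$ is therefore eventually increasing. By Jensen's inequality, the mean of $e^{2\sigma}$ over $\partial D_r$ stays above a positive constant. This contradicts the finiteness of the area.
\end{proof}

\section{Discussion and Outlook}
\subsection{The universal cover}
Theorem \ref{Thm:Main} implies that $\pi_1(M)$ is torsion-free, and infinite when $M$ is closed. We have not shown that the universal cover is diffeomorphic to $\R^n$, as it is in Theorem \ref{Thm:FY}. It would also be interesting to know whether its injectivity radius tends to infinity as $\epsilon\to0$. That seems to call for a version of Theorem \ref{Thm:Surface} for discs with short boundary.

\subsection{Higher rank}
If a flat has dimension at least three, the null lines in its complexification form a projective variety of positive dimension, on which every homogeneous polynomial of positive degree has a zero. So Lemma \ref{Lem:Roots} has no analogue, and our method says nothing about irreducible spaces of rank at least three. For products of three hyperbolic planes, the examples of Theorem \ref{Thm:IntroRank3} are not compact. We do not know whether closed examples exist.

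\appendix

\section{Appendix - The Harmonic Map Flow}
\label{App:Flow}
We prove Proposition \ref{Prop:SU} with the heat flow of Eells and Sampson \cite{ES64} and a blow-up argument as in Struwe \cite{Str85}.

Let $\kappa(p)\geq0$ be the positive part of the largest sectional curvature at $p\in N$. This function tends to zero at infinity, so it is bounded by some $\kappa_0>0$. Let $u\colon\Sph^2\times[0,T)\to N$ be a maximal smooth solution of the harmonic map flow on the unit sphere, and put $e\coloneqq\vert du\vert^2$. The Bochner formula and the energy identity give
\begin{equation}
(\partial_t-\Delta)e\leq-2e+\kappa(u)e^2,\qquad\int_{\Sph^2}e(\cdot,t)+2\int_0^t\int_{\Sph^2}\vert\partial_tu\vert^2=E_0
\label{eq:Flow}
\end{equation}
for a constant $E_0$. We will use the following observation several times. If $e$ and $\iint\vert\partial_tu\vert^2$ are bounded on a space-time cylinder of given size, then the image of the cylinder has bounded diameter. Indeed, each time slice has bounded diameter, and by the Cauchy-Schwarz inequality some point travels a bounded distance.

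\noindent\textbf{Step 1 -- The gradient is bounded:}
If not, there are points $(x_j,t_j)$ with $t_j\to T$ and
\[r_j^{-2}\coloneqq e(x_j,t_j)=\max_{\Sph^2\times[0,t_j]}e\to\infty.\]
Put $u_j(z,t)\coloneqq u(\exp_{x_j}(r_jz),t_j+r_j^2t)$. On each cylinder $\mathcal{C}_L\coloneqq D_L\times[-L^2,0]$, these maps solve the flow for domain metrics converging to the Euclidean one. Their energy densities satisfy $e_j\leq1=e_j(0,0)$ and $\int e_j(\cdot,t)\leq E_0$. Moreover $\iint_{\mathcal{C}_L}\vert\partial_tu_j\vert^2\to0$, since this is bounded by a tail of a convergent integral.

If $u_j(0,0)$ has a convergent subsequence, the images of each $\mathcal{C}_L$ stay in a compact set along it. By parabolic regularity, a further subsequence converges smoothly to a non-constant harmonic map $\C\to N$ of finite energy. This is excluded by assumption.

Otherwise $u_j(0,0)$ tends to infinity, so $\kappa_j\coloneqq\sup_{\mathcal{C}_L}\kappa(u_j)\to0$ for each $L$. By \eqref{eq:Flow}, $e^{-\kappa_jt}e_j$ is a subsolution of the heat equation on $\mathcal{C}_L$. The parabolic mean value inequality gives
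\[1=e_j(0,0)\leq CL^{-4}e^{\kappa_jL^2}\iint_{\mathcal{C}_L}e_j\leq Ce^{\kappa_jL^2}E_0L^{-2}\]
for large $j$, with a universal constant $C$. Letting first $j$ and then $L$ tend to infinity is a contradiction.

So $e$ is bounded. The image then stays in a compact set on bounded time intervals, and hence $T=\infty$.

\noindent\textbf{Step 2 -- The gradient becomes small:}
We claim that $\max e(\cdot,t)$ takes arbitrarily small values. Fix $x_0\in\Sph^2$. If the sequence $u(x_0,j)$, $j=1,2,\dots$, has a convergent subsequence, then a subsequence of $u(\cdot,j)$ converges smoothly to a harmonic sphere. By stereographic projection and our assumption, this sphere is constant, which gives the claim. Otherwise $\kappa(u)\to0$ uniformly as $t\to\infty$. Since $e$ is bounded, \eqref{eq:Flow} gives $(\partial_t-\Delta)e\leq-e$ for large $t$, and the claim follows from the maximum principle.

In particular, the condition
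\begin{equation}
\max e(\cdot,t)<\frac1{4\kappa_0}
\label{eq:Small}
\end{equation}
holds at some time. By \eqref{eq:Flow} and the maximum principle, it then holds at all later times.

\noindent\textbf{Step 3 -- Contracting families of spheres:}
Let $S$ be a closed manifold and let $U\colon S\times\Sph^2\to N$ be smooth. Run the flow on each $U(s,\cdot)$. By Step 2, the continuous dependence on the initial data and the compactness of $S$, there is a time at which \eqref{eq:Small} holds for all $s\in S$.

A map $v\colon\Sph^2\to N$ satisfying \eqref{eq:Small} sends the meridians from $x_0$ to $-x_0$ to curves of length less than $\pi/(2\sqrt{\kappa_0})$. The exponential map at $p=v(x_0)$ is a local diffeomorphism on the ball of radius $\pi/\sqrt{\kappa_0}$. By the Gauss lemma, the curves lift to that ball, starting at $0$. The end points of the lifts vary continuously in a discrete set, so they coincide. We get a lift $\tilde v\colon\Sph^2\to T_pN$ depending continuously on $v$, and the maps $\exp_p(\rho\,\tilde v)$, $0\leq\rho\leq1$, contract $v$. Thus $U$ is homotopic to a map which factors through $S$.

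Suppose the universal cover $\tilde N$ is not contractible. By the theorems of Whitehead and Hurewicz, there are $l\geq2$ and a smooth map $\Sph^l\to\tilde N$ representing a non-zero class in $H_l(\tilde N;\Z)$. Let $S=\Sph^{l-2}$ if $l\geq3$, and let $S$ be a point if $l=2$. Composing with a smooth map $S\times\Sph^2\to\Sph^l$ of degree one, we represent the same class by a map $S\times\Sph^2\to\tilde N$. Project it to $N$, apply the homotopy above, and lift the homotopy to $\tilde N$. The class is now represented by a map which factors through a manifold of dimension $l-2$. So it is zero, a contradiction. \qed

\section{Appendix - Smoothing}
\label{App:Smooth}
Here we prove Proposition \ref{Prop:Smooth}. Smoothing by the Ricci flow goes back to \cite{BMR84}. Write $\Ric^X=-cg^X$ with $c>0$. All constants depend only on $X$.

Let $(M,g)$ be complete and $\epsilon$-pinched around $X$, with $\epsilon\leq1$. By Shi's theorem \cite{Shi89}, there is a complete Ricci flow $g(t)$, $0\leq t\leq T$, with $g(0)=g$ and $\vert\nabla^lR\vert\leq C_lt^{-l/2}$ for all $l\geq0$. Put
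\[c(t)\coloneqq\frac c{1+2ct},\qquad E\coloneqq\Ric+c(t)g(t).\]
Then $\vert E\vert\leq C\epsilon$ at $t=0$. With $\Delta_L$ the Lichnerowicz Laplacian, the equations $\partial_t\Ric=\Delta_L\Ric$ and $c'(t)=-2c(t)^2$ give
\[\partial_tE=\Delta_LE-2c(t)E,\qquad\partial_t\left(\frac{g(t)}{1+2ct}\right)=-\frac{2E}{1+2ct}.\]
So $(\partial_t-\Delta)\vert E\vert^2\leq C\vert E\vert^2$. The maximum principle holds for bounded subsolutions along a complete Ricci flow of bounded curvature \cite[Chapter 12]{Chow08}, and it gives $\vert E\vert\leq C\epsilon$ on $[0,T]$. The complete metric $\hat g\coloneqq g(T)/(1+2cT)$ therefore satisfies
\begin{equation}
e^{-C\epsilon}g\leq\hat g\leq e^{C\epsilon}g,\qquad\vert\hat\nabla^l\hat R\vert\leq C_l.
\label{eq:Smoothed}
\end{equation}

We claim that $\hat g$ is strongly $\delta$-pinched when $\epsilon$ is small. If not, there are $\epsilon_j$-pinched manifolds $(M_j,g_j)$ with $\epsilon_j\to0$, and points $p_j$ at which the claim fails for $\hat g_j$. Pull both metrics back by the exponential map of $g_j$ to a ball of small fixed radius in $T_{p_j}M_j$. By the Rauch comparison theorem they are uniformly equivalent to the Euclidean metric there. By \cite{CGT82}, their injectivity radii near the origin are then bounded below.

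Fix $p>\dim X$. By \cite{JK82}, \cite{And90}, there are $g_j$-harmonic coordinates on a ball of fixed size around the origin, in which $g_j$ is uniformly positive and bounded in $W^{2,p}$. Pass to a subsequence converging weakly in $W^{2,p}$ and strongly in $C^1$ to a metric $g_\infty$. In harmonic coordinates,
\[g_j^{ab}\partial_a\partial_bg_j=-2\Ric_{g_j}+\mathcal N(g_j,\partial g_j)=2cg_j+\mathcal N(g_j,\partial g_j)+\mathcal O(\epsilon_j)\]
for a universal smooth function $\mathcal N$. The right hand side converges uniformly. By the $L^p$-estimates, $g_j\to g_\infty$ strongly in $W^{2,p}_{loc}$, and $g_\infty$ is Einstein and smooth. The curvature tensors converge in $L^p_{loc}$, so $g_\infty$ is $0$-pinched around $X$.

The next step is an argument of Tricerri and Vanhecke \cite{TV86}. Every Einstein metric satisfies the Lichnerowicz formula
\[\frac12\Delta\vert R\vert^2=\vert\nabla R\vert^2+\Phi(R),\]
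where $\Phi$ is a universal polynomial, invariant under the orthogonal group. On $X$ this says $\Phi(R^X)=0$. For $g_\infty$, the function $\vert R\vert^2$ is constant and $\Phi(R)=\Phi(R^X)$, so $\nabla R=0$.

By \eqref{eq:Smoothed} and the Cheeger-Gromov compactness theorem, a subsequence of the $\hat g_j$ converges smoothly near the origin, up to diffeomorphisms, to a metric $\hat g_\infty$. The first half of \eqref{eq:Smoothed} shows that small balls around the base points of $\hat g_\infty$ and $g_\infty$ are isometric as metric spaces. By the Myers-Steenrod theorem, they are isometric as Riemannian manifolds. Hence $\hat g_j$ satisfies the strong $\delta$-pinching condition at $p_j$ for large $j$, a contradiction. \qed

\end{document}
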